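\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\hy}{\hat y}
\DeclareMathOperator{\dv}{div}

\title[A non-polyhedral soap film cone]{A non-polyhedral soap film cone\\ in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider area-minimizing partitions of Euclidean space and ask whether the minimizing cones must be polyhedral below the dimension of the Simons cone. We show that they need not be, by constructing a minimizing cone in $\R^7$ with eleven chambers and curved interfaces.
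\end{abstract}

\maketitle

\section{Introduction}

We study partitions $E=(E_i)$ of $\R^n$ into finitely many chambers which locally minimize the total area of the interfaces,
\begin{equation}\label{e:area}
 \cA(E;B)=\sum_{i<j}\cH^{n-1}(\partial^*E_i\cap\partial^*E_j\cap B).
\end{equation}
We are interested in the lowest dimension in which a minimizing cone can have a curved interface. These cones are the models for the singularities of soap films and bubble clusters.

With two chambers the answer is eight. Simons \cite{s68} showed that minimizing cones are hyperplanes when $n\le7$, and Bombieri, De Giorgi and Giusti \cite{bdg69} found a curved one in $\R^8$. With more chambers there are singular cones already in the plane, and the natural form of Simons' theorem would say that for $n\le7$ every minimizing cone is \emph{polyhedral}, that is, contained in finitely many hyperplanes. This is true in $\R^3$, where Taylor \cite{t76} classified the cones. In higher dimensions the classification is open, see \cite{sm96,cs16}. Lawlor and Morgan \cite{lm94} proved that the cone over the $(n-2)$-skeleton of a regular simplex is minimizing, and Brakke \cite{b91} did the same for the cube when $n\ge4$. Regularity near polyhedral cones is studied in \cite{ces22}. More recently, minimizing clusters modeled on curved cones were built in \cite{bnns25,nns26}, and curved minimizing capillary cones in \cite{ftw26}, all in ambient dimension at least eight. To our knowledge, every minimizing cone for \eqref{e:area} found so far in dimension $n\le7$ is polyhedral. Curved cones in low dimensions were known for anisotropic energies \cite{m91}.

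In this paper we show that Simons' theorem does not extend to soap films. We write points of $\R^7$ as $(x,y)\in\R^2\times\R^5$. Let $\cP=\{\pm e_1,\dots,\pm e_5\}$, and let $Q_p\subset\R^5$ be the open cone over the facet of the cube $[-1,1]^5$ with center $p\in\cP$. We construct a one-homogeneous function $h$, positive away from the origin, for which the eleven chambers
\begin{equation}\label{e:cone}
 E_0=\{|x|>h(y)\},\qquad E_p=\{|x|<h(y),\ y\in Q_p\}\quad(p\in\cP)
\end{equation}
form a minimizing partition. The interface $\{|x|=h(y)\}$ is a union of circles and has no flat piece. This is our main result, Theorem \ref{t:main}. Dimensions $4$, $5$ and $6$ remain open.

The method has a parallel in the work of Allen, Barker, Gardiner and Zhao \cite{abgz21} on the one-phase problem, which follows De Silva and Jerison \cite{dj09}. There a homogeneous solution is enclosed between two families of barriers, obtained by adding and subtracting a term of lower homogeneity. Scale invariance reduces the barrier inequalities to inequalities in one variable, and the two sides need different constructions. Partitions have no comparison principle, so in place of barriers we use a zero-homogeneous vector field which plays the part of their normal, as De Philippis and Paolini \cite{dp09} did for the Simons cone. The term of lower homogeneity is analogous to a radial tilt of this field, as in Lawlor's criterion \cite{l91}. We then use the field as one member of a paired calibration \cite{lm94,b91}.

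Unlike the solution in \cite{abgz21}, our $h$ solves a partial differential equation which does not reduce to an ordinary one, and we have no formula for it. The barrier field is therefore designed to work for every solution satisfying certain sign conditions. No computer assistance is needed.

\subsection{Outline and Notation}
In Section \ref{s:prelim} we recall paired calibrations and give an explicit one for the cube. In Section \ref{s:solution} we construct $h$. In Section \ref{s:inside} we build the barrier field inside $E_0$. In Section \ref{s:outside} we build it outside $E_0$ and prove Theorem \ref{t:main}. We use the following notation.
\begin{itemize}
 \item $r=|x|$ and $e_r=x/r$.
 \item $\|y\|=\max_j|y_j|$, $\hy=y/\|y\|$, and $\langle q\rangle=\sqrt{1+|q|^2}$.
 \item $Q=Q_{e_1}=\{y_1>\max_{j\ge2}|y_j|\}$ and $C=\{y_1\ge y_2\ge\dots\ge y_5\ge0\}$.
 \item A function on $\R^5$ is \emph{invariant} if it is unchanged by permutations and sign changes of the coordinates.
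 \item The \emph{roots} are the vectors $e_i$ and $e_i\pm e_j$ with $i\ne j$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Paired calibrations}
All partitions consist of sets of locally finite perimeter. We call $E$ \emph{minimizing} if $\cA(E;B)\le\cA(E';B)$ for every ball $B$ and every partition $E'$ with $E_i\triangle E_i'\Subset B$ for all $i$. On $E_{ij}=\partial^*E_i\cap\partial^*E_j$ we let $\nu_{ij}$ be the unit normal pointing into $E_i$. The next lemma is the principle of \cite{lm94,b91}, with an inequality for the divergence.

\begin{lemma}\label{l:paired}
Let $E$ be a partition of $\R^7$, and let $X_i$ be bounded vector fields with $\dv X_i\in L^1_{loc}$. Suppose that for all $i\neq j$:
\begin{enumerate}
 \item $|X_i-X_j|\le\sqrt2$ almost everywhere;
 \item $\dv X_i\ge\dv X_j$ almost everywhere in $E_i$;
 \item at $\cH^6$-almost every point of $E_{ij}$, the field $X_i-X_j$ is continuous and equals $\sqrt2\,\nu_{ij}$.
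\end{enumerate}
Then $E$ is minimizing.
\end{lemma}

\begin{proof}
Let $X_i^\epsilon$ be mollifications. For any partition $E'$, the set $\partial^*E_i'$ is the disjoint union of the $E'_{ij}$ up to a null set \cite[Section 4.4]{afp00}. Hence
\[
 \sum_i\int_B X_i^\epsilon\cdot dD\chi_{E_i'}=\sum_{i<j}\int_{E'_{ij}\cap B}(X_i^\epsilon-X_j^\epsilon)\cdot\nu'_{ij}\,d\cH^6\le\sqrt2\,\cA(E';B).
\]
For $E'=E$ the left side tends to $\sqrt2\,\cA(E;B)$ by (3). For a competitor $E'$ we subtract, integrate by parts and let $\epsilon\to0$:
\[
 \sqrt2\,\big(\cA(E';B)-\cA(E;B)\big)\ge\sum_i\int(\chi_{E_i}-\chi_{E_i'})\dv X_i=\sum_{i\ne j}\int_{E_i\cap E_j'}\dv(X_i-X_j).
\]
The right side is nonnegative by (2).
\end{proof}

\subsection{The cone over the cube}
Brakke \cite{b91} calibrated the partition $(Q_p)$ of $\R^5$. We need a calibration with one additional property, so we give our own formula. For $\sigma\in[0,2]$ let
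\[
 B(\sigma)=\min\{\sigma/3,\,1/9\},\qquad S(\sigma)=1-4\int_0^\sigma B,\qquad V=S-(1-\sigma)B.
\]
Then $0\le S\le1$ and $V=1-\sigma/3-3B^2>0$. Since $\sigma\ge3B$ and $6B+9B^2<1$,
\begin{equation}\label{e:VB}
 V^2\le(1-B-3B^2)^2\le1-2B-4B^2 .
\end{equation}
For $p\in\cP$ we put $\tau_p=p\cdot\hy$ and define
\begin{equation}\label{e:Xp}
 X_p=S_p\,p-B_p\,\hy,
\end{equation}
where the subscript $p$ on $S$, $B$ or $V$ means evaluation at $\sigma=1-\tau_p$. Note that $X_p\cdot p=V_p$.

\begin{lemma}\label{l:cube}
The fields $X_p$ are bounded and locally Lipschitz on $\R^5\setminus\{0\}$. Moreover:
\begin{enumerate}
 \item $X_p=p$ on $\overline{Q_p}\setminus\{0\}$, and $-1/\|y\|\le\dv X_p\le0$.
 \item $|X_p-X_q|\le\sqrt2$ for all $p,q\in\cP$.
 \item Let $y\in Q$ and $0\le\gamma\le1/4$. Let $\eta=\eta_0-\gamma\hy$, where $\eta_0\cdot e_1=\|\eta_0\|$ and $\eta_0\cdot y\ge0$. Then for all $q\in\cP$,
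 \[
  |X_q+\eta|^2\le|e_1+\eta|^2+2(\gamma-1/8)_+ .
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $\overline{Q_p}$ we have $\tau_p=1$. Where $|\tau_p|<1$ we have $\dv X_p=(-S'-4B)/\|y\|=0$. In $Q_{-p}$ we have $\dv X_p=-4B/\|y\|$.

(2) Let $q\ne\pm p$. We may assume $\tau_p\le\tau_q$, so that $B_p\ge B_q\ge0$. Since $|\hy|^2\le4+\tau_p^2$,
\[
\begin{aligned}
 |X_p-X_q|^2&=S_p^2+S_q^2+2(B_p-B_q)(\tau_qS_q-\tau_pS_p)+(B_p-B_q)^2|\hy|^2\\
 &\le S_p^2+1+2B_p(1-\tau_pS_p)+B_p^2(4+\tau_p^2)=1+V_p^2+2B_p+4B_p^2 .
\end{aligned}
\]
This is at most $2$ by \eqref{e:VB}. If $q=-p$, the $p$-component of $X_p-X_q$ is $V_p+V_{-p}\in[0,4/3]$, and the other four components have size at most $1/9$. Thus $|X_p-X_q|^2\le148/81<2$.

(3) We have $\eta_0\cdot X_q=S_q\,\eta_0\cdot q-B_q\,\eta_0\cdot\hy\le\eta_0\cdot e_1$, so it is enough to treat $\eta_0=0$. We drop the subscript $q$. Then
\[
 |X_q-\gamma\hy|^2-|e_1-\gamma\hy|^2=V^2-1+2\gamma(1-V\tau)+(B^2+2B\gamma)(|\hy|^2-\tau^2),
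\]
which is at most
\[
 e(\sigma):=V^2+4B^2-1+2\gamma(1-V\tau+4B),\qquad \tau=1-\sigma.
\]
For $\sigma\le1/3$ we have $\sigma=3B$ and $1-V\tau=4B-9B^3$. By \eqref{e:VB}, $e\le2B(8\gamma-1)\le2(\gamma-1/8)_+$. For $\sigma\ge1/3$ we have $\tau\le V$, so $e'=-\frac23V+2\gamma(V+\tau/3)\le0$.
\end{proof}

\section{The homogeneous solution}\label{s:solution}

For a Lipschitz function $h$ we set
\begin{equation}\label{e:Ab}
 A=\frac{\sqrt2}{\langle\nabla h\rangle},\qquad b=A\nabla h-p\quad\text{ in }Q_p .
\end{equation}
The vector $(-Ae_r,\,p+b)$ is normal to $\{r=h(y)\}$, points into $E_p$, and has length $\sqrt2$. The partition \eqref{e:cone} is stationary when
\begin{equation}\label{e:pde}
 \dv b=A/h\quad\text{ in the sense of distributions on }\R^5\setminus\{0\}.
\end{equation}
Inside $Q_p$ this is the minimal surface equation for $\{r=h\}$. Across $\partial Q_p$ it is the weak form of the $120^\circ$ condition. The goal of this section is the following.

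\begin{theorem}\label{t:h}
There is an invariant, one-homogeneous Lipschitz function $h\ge\|y\|$, smooth in each $Q_p$, which satisfies \eqref{e:pde} and
\begin{equation}\label{e:signs}
 b_1\ge|b_j|,\qquad b_jy_j\ge0\qquad\text{ in $Q$, for all }j.
\end{equation}
\end{theorem}

To avoid boundary conditions on a domain with corners, we replace \eqref{e:pde} by a degenerate equation in which the walls $\partial Q_p$ do not appear. We then show that the solution avoids the degenerate gradients.

\subsection{A convex integrand}
Let $\alpha(b)=(1-2\|b\|-|b|^2)^{1/2}$, defined where the radicand is nonnegative, and let
\[
 F(q)=\max_b\,\big(\alpha(b)+b\cdot q\big),\qquad q\in\R^5 .
\]
The function $\alpha+|b|^2/2$ is concave. Hence the maximum is attained at a single point $b(q)$, and $F$ is an invariant convex function with $\nabla F=b(q)$ and $0\le D^2F\le I$. Since $\alpha$ has infinite slope where it vanishes, $A(q):=\alpha(b(q))$ lies in $(0,1]$. The maximum point is characterized by
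\begin{equation}\label{e:opt}
 \pi(q):=A(q)\,q-b(q)\ \text{ is a subgradient of $\|\cdot\|$ at }b(q).
\end{equation}
In particular $A(q)\le2/|q|$. From $A=F-q\cdot\nabla F$ we get $\nabla A=-D^2F\,q$ almost everywhere. We will often use that the gradient of an invariant convex function maps $C$ into $C$. Finally, define the convex function
\[
 \Gamma(q)=\langle q\rangle/\sqrt2-q_1+\max_{j\ge2}|q_j| .
\]

\begin{lemma}\label{l:F}
If $\Gamma(q)\le0$, then $A(q)=\sqrt2/\langle q\rangle$, $b(q)=A(q)q-e_1$ and $b_1(q)=\|b(q)\|$. If $q\in C$ and $\Gamma(q)>0$, then $(e_1-e_2)\cdot\nabla F=0$ in a neighborhood of $q$.
\end{lemma}

\begin{proof}
Let $\Gamma(q)\le0$, and put $A=\sqrt2/\langle q\rangle$ and $b=Aq-e_1$. Then $b_1=\|b\|$, so $\alpha(b)^2=2-|e_1+b|^2=A^2$. Thus \eqref{e:opt} holds with $\pi=e_1$.

Now let $q\in C$ and $\Gamma(q)>0$. Then $b=b(q)\in C$. If $\pi=e_1$, then $A^2\langle q\rangle^2=A^2+|e_1+b|^2=2$, and so $A\,\Gamma(q)=b_2-b_1\le0$. Hence $\pi\ne e_1$. Also $\pi\in C$: if $b=0$ then $\pi=q$, and otherwise $\pi_j=Aq_j-b_1\ge0$ for the indices with $b_j=b_1$ and $\pi_j=0$ for the rest. Therefore either $\sum|\pi_j|<1$, or both $\pi_1$ and $\pi_2$ are positive. These are open conditions on $q$, and by \eqref{e:opt} each of them forces $b_1=b_2$.
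\end{proof}

\subsection{An approximate problem}
We call an invariant one-homogeneous Lipschitz function $h$ \emph{monotone} if $(n\cdot y)(n\cdot\nabla h)\ge0$ almost everywhere for every root $n$. Equivalently, $\nabla h\in C$ almost everywhere in $C$. Using the roots $e_j$ and then the roots $e_1-e_j$, we find
\[
 h(e_1)\le h(\hy)\le h(1,\dots,1)\le h(5e_1).
\]
In $C$, Euler's identity gives $y_1\partial_1h\le h\le|y||\nabla h|$, and $|\nabla h|\le\sqrt5\,\partial_1h$. Thus a monotone function satisfies
\begin{equation}\label{e:harnack}
 h(e_1)\|y\|\le h\le5h(e_1)\|y\|,\qquad h(e_1)/\sqrt5\le|\nabla h|\le5\sqrt5\,h(e_1).
\end{equation}

Let $\cS$ be the set of monotone functions with $\Gamma(\nabla h)\le0$ almost everywhere in $Q$. It is convex and contains $\|y\|$. Since $\Gamma(q)\le0$ implies $q_1\ge1$, every $h\in\cS$ satisfies $h\ge\|y\|$. By \eqref{e:harnack}, $\cS$ is closed in $L^2(S^4)$. Let $\Pi$ be the nearest point projection of $L^2(S^4)$ onto $\cS$. By \eqref{e:harnack} again, $\Pi$ maps bounded sets to uniformly Lipschitz sets, and so it is continuous into $C^{1/2}(S^4)$.

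Let $\varrho_\epsilon$ be a radial mollifier supported in the ball of radius $\epsilon$. Set $F_\epsilon=F*\varrho_\epsilon+\epsilon|q|^2/2$ and $A_\epsilon=A*\varrho_\epsilon$.

\begin{lemma}\label{l:approx}
For $0<\epsilon\le1/10$ there is a monotone solution $H_\epsilon\in C^2(\R^5\setminus\{0\})$ of
\begin{equation}\label{e:approx}
 \dv\nabla F_\epsilon(\nabla H)=A_\epsilon(\nabla H)/\Pi H ,
\end{equation}
and $|\nabla H_\epsilon|$ is bounded independently of $\epsilon$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $F^s=(1-s)|q|^2/2+sF_\epsilon$, and consider invariant one-homogeneous $C^2$ solutions of
\begin{equation}\label{e:homotopy}
 \dv\nabla F^s(\nabla H)=R^s[H]:=(1-s)/|y|+sA_\epsilon(\nabla H)/\Pi H .
\end{equation}
Every such solution is monotone. Indeed, put $f=1/\Pi H$ and let $n$ be a root. In the half-space $\{n\cdot y>0\}$ the derivative $H_n=n\cdot\nabla H$ satisfies, weakly,
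\[
 \dv(D^2F^s\nabla H_n)-sf\,\nabla A_\epsilon\cdot\nabla H_n=(1-s)\,n\cdot\nabla|y|^{-1}+sA_\epsilon\,n\cdot\nabla f\le0 .
\]
It is zero-homogeneous, and it vanishes on $\{n\cdot y=0\}$ by invariance. The strong maximum principle gives $H_n\ge0$.

Any two vectors $\xi,y\in C$ satisfy $\xi\cdot y\ge\xi_1y_1\ge|\xi||y|/5$. Integrating \eqref{e:homotopy} over the unit ball, we obtain
\begin{equation}\label{e:flux}
 \frac15\int_{S^4}|\nabla F^s(\nabla H)|\le\int_{|y|<1}R^s[H].
\end{equation}
We have $|\nabla F^s(q)|\ge\epsilon|q|$ and $R^s[H]\le\sqrt5/|y|$. So \eqref{e:flux} and \eqref{e:harnack} bound $|\nabla H|$ in terms of $\epsilon$ alone. The equation is uniformly elliptic, and the De Giorgi and Schauder estimates \cite{gt01} then bound $H$ in $C^2(S^4)$, uniformly in $s$.

We identify one-homogeneous functions with their restrictions to $S^4$. For an invariant $h\in C^{1,1/2}(S^4)$, let $T_sh$ be the one-homogeneous solution $H$ of
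\[
 \partial_{ij}F^s(\nabla h)\,\partial_{ij}H-9H/|y|^2=R^s[h]-9h/|y|^2 .
\]
Since $D^2F^s\le2I$, this is a linear elliptic equation on $S^4$ whose zeroth order coefficient is at most $8-9<0$. Thus $T_s$ is a compact homotopy on the space of invariant functions, and its fixed points are the solutions of \eqref{e:homotopy}. The map $T_0$ is affine. The linear part of $I-T_0$ is injective, because a one-homogeneous harmonic function is linear and so is invariant only if it vanishes. The Leray--Schauder degree of $I-T_s$ on a large ball is therefore $\pm1$, and $T_1$ has a fixed point $H_\epsilon$.

For the uniform bound we use \eqref{e:flux} with $s=1$. As $|q|\to\infty$ we have $A_\epsilon(q)\to0$, uniformly in $\epsilon$. When $A(q)\le1/2$ we have $|b(q)|>3/10$, and so $|\nabla F_\epsilon(q)|\ge|b(q)|-\epsilon\ge1/5$. If $H_\epsilon(e_1)$ were large, then $|\nabla H_\epsilon|$ would be large everywhere by \eqref{e:harnack}, and \eqref{e:flux} would fail.
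\end{proof}

\begin{lemma}\label{l:avoid}
For every $\delta>0$, we have $(\Gamma(\nabla H_\epsilon)-\delta)_+\to0$ in $L^1_{loc}(Q)$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
The positive constants $c,c_1,c_2$ below do not depend on $\epsilon$. Write $H=H_\epsilon$, $f=1/\Pi H$, $\ba=D^2F_\epsilon(\nabla H)$ and $\beta=f\,\nabla A_\epsilon(\nabla H)$, and set $|\xi|_\ba^2=\xi\cdot\ba\xi$. From $\nabla A=-D^2F\,q$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:drift}
 |\beta\cdot\xi|\le c_1|\xi|_\ba/|y| .
\end{equation}
Differentiating \eqref{e:approx} gives $\dv(\ba\nabla\partial_kH)-\beta\cdot\nabla\partial_kH=A_\epsilon\,\partial_kf$.

The function $\Gamma$ is the maximum of the eight smooth convex functions $\Gamma_*(q)=\langle q\rangle/\sqrt2-q_1\pm q_j$, $j\ge2$. In $Q$ the vector $\bar q=\nabla\Pi H$ is bounded and satisfies $\Gamma(\bar q)\le0$. Hence, for every $q$,
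\[
 -\nabla\Gamma_*(q)\cdot\bar q\ge(\langle\bar q\rangle-|\bar q|)/\sqrt2,
\]
and the right side is bounded below. Since $\nabla f=-f^2\bar q$, each $\Gamma_*(\nabla H)$ is a weak solution of
\begin{equation}\label{e:sub}
 \dv(\ba\nabla G)-\beta\cdot\nabla G\ge c\,|y|^{-2}\quad\text{ in }Q .
\end{equation}
The same is then true of their maximum $G=\Gamma(\nabla H)$.

Let $\chi=\chi_0(y_1-\max_{j\ge2}|y_j|)$, where $\chi_0$ is a smooth step function vanishing on a neighborhood of $(-\infty,0]$. Let $\psi=(1+|y|)^{-6}$ and $\phi=(G-\delta)_+$. We test \eqref{e:sub} with $\chi^2\psi\phi^m$, which decays fast enough at infinity to be admissible. By \eqref{e:drift} and $|\nabla\psi|\le6\psi/|y|$,
\[
 m\int\chi^2\psi\phi^{m-1}|\nabla G|_\ba^2+c\int\frac{\chi^2\psi\phi^m}{|y|^2}\le c_2\int\chi\psi\phi^m|\nabla G|_\ba\Big(\frac{\chi}{|y|}+|\nabla\chi|_\ba\Big).
\]
Young's inequality absorbs the first integral and leaves
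\[
 c\int\frac{\chi^2\psi\phi^m}{|y|^2}\le\frac{c_2^2}{m}\int\psi\phi^{m+1}\Big(\frac{\chi^2}{|y|^2}+|\nabla\chi|_\ba^2\Big).
\]
As $\phi$ is bounded independently of $\epsilon$, we may fix $m$ so large that the first term on the right is at most half of the left side.

In $C$, the vector $\nabla\chi$ is parallel to $n=e_1-e_2$. On $C\cap\{\phi>0\}$, the gradient $\nabla H$ lies in a fixed compact subset of $C\cap\{\Gamma>0\}$. For small $\epsilon$, Lemma \ref{l:F} therefore gives $\ba n=\epsilon n$ there. By invariance, $|\nabla\chi|^2_\ba=\epsilon|\nabla\chi|^2$ on all of $Q\cap\{\phi>0\}$. We conclude that $\int\chi^2\psi\phi^m|y|^{-2}=O(\epsilon)$. Since $\chi_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:h}]
Along a subsequence, $H_\epsilon\to h$ locally uniformly and $\nabla H_\epsilon\rightharpoonup\nabla h$. The limit is monotone. Since $\Gamma$ is convex, Lemma \ref{l:avoid} gives $\Gamma(\nabla h)\le0$ in $Q$. Thus $h\in\cS$, and $\Pi H_\epsilon\to h$.

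Let $\vartheta\in C_c^\infty(\R^5\setminus\{0\})$ be nonnegative. We test \eqref{e:approx} with $\vartheta(H_\epsilon-h)$ and use that $\nabla F_\epsilon-b=O(\epsilon)$ on bounded sets. Since $0\le D^2F\le I$, we get
\[
 \int\vartheta\,|b(\nabla H_\epsilon)-b(\nabla h)|^2\le\int\vartheta\,\big(b(\nabla H_\epsilon)-b(\nabla h)\big)\cdot\nabla(H_\epsilon-h)\to0 .
\]
As $A=\alpha(b)$, we may pass to the limit and obtain $\dv b(\nabla h)=A(\nabla h)/h$. By Lemma \ref{l:F} and invariance, $A(\nabla h)$ and $b(\nabla h)$ are the functions in \eqref{e:Ab}, and $b_1=\|b\|$ in $Q$. Also $b(\nabla h)\in C$ in $C$, which gives $b_jy_j\ge0$. Finally, in $Q_p$ the Lipschitz function $h$ is a weak solution of $\dv(\nabla h/\langle\nabla h\rangle)=1/(h\langle\nabla h\rangle)$, so it is smooth there \cite{gt01}.
\end{proof}

\section{A barrier field inside the central chamber}\label{s:inside}

From now on $h$ is the function of Theorem \ref{t:h}. We keep the fields \eqref{e:Xp} for the chambers $E_p$, regarded as independent of $x$, and we look for the field $X_0$. All formulas are equivariant, so we compute for $y\in Q$. Let
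\[
 \rho=h/r,\qquad w=\|y\|/h,\qquad v=1/(1+b\cdot\hy),
\]
so that $E_0=\{\rho<1\}$. Euler's identity for $h$, together with \eqref{e:Ab} and \eqref{e:signs}, gives
\begin{equation}\label{e:rel}
 w=Av,\qquad A^2=1-2b_1-|b|^2,\qquad b\cdot\hy\ge b_1\ge0,\qquad 0<A,v\le1 .
\end{equation}
On each side of $\{\rho=1\}$ we take
\begin{equation}\label{e:X0}
 X_0=(AU\,e_r,\,-\eta),\qquad \eta=b+f(\rho)\,w^2D-AwW\hy .
\end{equation}
Here $D$ is a bounded zero-homogeneous field on $\R^5$ whose divergence is a function. The coefficients $U$ and $W$ depend on $\rho$ and on the direction $\hy$. They will be bounded and locally Lipschitz in $\rho$, with
\begin{equation}\label{e:match}
 f=0,\qquad U=1,\qquad W=0\qquad\text{ at }\rho=1 .
\end{equation}
The term with $W$ is the radial tilt. The field $D$ moves divergence from one direction $\hy$ to another. Define
\[
 K=vD_1,\qquad L=w^2h\,(\dv D)/A,\qquad M=v^2(e_1+b)\cdot D .
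\]

\begin{lemma}\label{l:formulas}
With primes denoting derivatives in $\rho$,
\begin{align}
 -\frac hA\dv X_0&=1+f(L+2K-2M)+\rho f'M-4W-\rho W'-\rho U+\rho^2U',\label{e:div}\\
 |X_{e_1}-X_0|^2&=2+A^2\big(U^2-1+2fM-2W+w^2|fvD-W\hy|^2\big).\label{e:norm}
\end{align}
The distributional divergence of $X_0$ has no singular part.
\end{lemma}

\begin{proof}
We have $w^2D\cdot\nabla h=AM$ and $\nabla w=(e_1-w\nabla h)/h$. Hence
\[
 \dv(fw^2D)=\frac Ah\big(fL+\rho f'M+2f(K-M)\big).
\]
The field $AwW\hy=AWy/h$ is radial in $y$, and $AUe_r$ is radial in $x$. In polar coordinates their divergences are $\frac Ah(4W+\rho W')$ and $\frac Ah(\rho U-\rho^2U')$, and no derivative in the direction $\hy$ occurs. Together with \eqref{e:pde} this gives \eqref{e:div}.

These computations hold in the sense of distributions across the walls $\partial Q_p$, because $fw^2$ is locally Lipschitz. They hold across $\{\rho=1\}$ by \eqref{e:match}. The sets $\{x=0\}$ and $\{y=0\}$ have codimension at least two, so they carry no divergence of a bounded field.

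For \eqref{e:norm}, write $X_{e_1}-X_0=(-AUe_r,\,e_1+b+Aw(fvD-W\hy))$. Expand the square using $A^2+|e_1+b|^2=2$ and $(e_1+b)\cdot\hy=1/v$.
\end{proof}

In $E_0$ we put $t=1-\rho\in(0,1)$ and $\theta=1-w^2\in[0,1)$, and we choose
\begin{equation}\label{e:inchoice}
 f=-t,\qquad D=\tfrac35b,\qquad W=\tfrac12t(1-gt),\qquad U=1+ut-\tfrac32gt^2,
\end{equation}
where $u=\frac12+M$ and $g=0.8-0.3\theta-0.15\theta^2$. All decimals are exact. By \eqref{e:pde}, $L=0.6\,w^2$. The next lemma replaces any quantitative knowledge of $h$.

\begin{lemma}\label{l:bounds}
For $D=\frac35b$ we have
\[
 0\le M\le0.15(\theta+\theta^2),\qquad M-K\le0.15\,\theta^2,
\]
and for every $\omega\ge0$,
\[
 |vD+\omega\hy|^2\le5\omega^2+1.2\,\omega\theta+0.13\,\theta^2 .
\]
\end{lemma}

\begin{proof}
Let $P=vb_1$ and $R=v|(b_2,\dots,b_5)|$. By \eqref{e:signs} and \eqref{e:rel} we have $R\le2P$ and $P\le v\le1-P$, and
\[
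 \theta=1-v^2+2vP+P^2+R^2\ge4P-2P^2+R^2 ,
\]
since the middle expression decreases in $v$ for $v\ge P$. As $R/2\le P\le1/2$, this gives $P\le\theta/3$ and $R\le\theta/2$. Next, $K=0.6P$ and
\[
 M=0.6\,(vP+P^2+R^2)\le0.6\,(P+R^2).
\]
This proves the bound on $M-K$. The bound on $M$ follows from
\[
 P+R^2\le\theta/4+P^2/2+3R^2/4\le(\theta+\theta^2)/4 .
\]
Finally, $|\hy|^2\le5$, $\;vD\cdot\hy=0.6(1-v)\le0.6\,\theta$, and $|vD|^2=0.36(P^2+R^2)\le0.13\,\theta^2$.
\end{proof}

\begin{theorem}\label{t:inside}
With the choice \eqref{e:inchoice}, in $E_0$ we have $\dv X_0\ge0$ and $|X_q-X_0|\le\sqrt2$ for all $q\in\cP$.
\end{theorem}

\begin{proof}
Substituting in \eqref{e:div}, we find
\[
 -\frac hA\dv X_0=t\big(2g-1-L+2(M-K)\big)-\tfrac32gt^2(1-t).
\]
Since $2g=1+L-0.3\theta^2$, this is nonpositive by Lemma \ref{l:bounds}.

Substituting in \eqref{e:norm}, we find $|X_{e_1}-X_0|^2=2-A^2t^2\Phi(t)$, where
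\[
 \Phi(t)=2g-(u-\tfrac32gt)^2-w^2\big|vD+\tfrac12(1-gt)\hy\big|^2
\]
is concave in $t$. By Lemma \ref{l:bounds}, $u^2\le0.25+0.15\theta+0.24\theta^2$. Therefore
\[
\begin{aligned}
 \Phi(0)&\ge1.35-0.75\theta-0.54\theta^2-(1-\theta)(1.25+0.6\theta+0.13\theta^2)\\
 &=(1-\theta)(0.1-0.07\theta^2)+0.06\theta^3\ge0 .
\end{aligned}
\]
Since $0.5\le u\le0.8$ and $0.35\le g\le0.8-0.3\theta$, we have $|u-\frac32g|\le0.7-0.4\theta$. Also $\frac12(1-g)\le0.1+0.225\theta$, so Lemma \ref{l:bounds} gives $|vD+\frac12(1-g)\hy|^2\le0.05+\theta$. Therefore
\[
 \Phi(1)-w^2\ge2g-(0.7-0.4\theta)^2-(1-\theta)(1.05+\theta)=0.06+0.01\theta+0.54\theta^2>0 .
\]
By concavity $\Phi(t)\ge tw^2$. Put $s=wt$. As $w\le A$, we obtain
\begin{equation}\label{e:slack}
 |X_{e_1}-X_0|^2\le2-A^2w^2t^3\le2-As^3 .
\end{equation}

For the other $q$ we write $\eta=(1-0.6\,tw^2)\,b-\gamma\hy$, with $\gamma=AwW\ge0$. From $w\le1-\theta/2-\theta^2/8$ we get $g\ge0.8\,w$. Hence
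\[
 \gamma\le A(s/2-0.4s^2)<1/4 .
\]
Lemma \ref{l:cube}(3), which applies by \eqref{e:signs}, and \eqref{e:slack} now give
\[
 |X_q-X_0|^2\le2-As^3+A\,(s-0.8s^2-1/4)_+ .
\]
It remains to see that $s^3+0.8s^2-s+1/4\ge0$ for $s\ge0$. This follows from $s^3\ge s/3-2/27$, since $0.8s^2-\frac23s+\frac{19}{108}$ has negative discriminant.
\end{proof}

\section{A barrier field outside the central chamber}\label{s:outside}

Outside $E_0$ the field $X_0$ must remain of controlled divergence up to the axis $\{x=0\}$, which calls for a different choice in \eqref{e:X0}. We put $t=1-1/\rho\in(0,1)$ and take
\begin{equation}\label{e:outD}
 f=t,\qquad D_j=-\tfrac17\,\hy_j(1-\hy_j^2)\quad(j=1,\dots,5).
\end{equation}
The field $D$ is locally Lipschitz on $\R^5\setminus\{0\}$. In $Q$, with $z=|\hy|^2-1\in[0,4]$, we have
\[
 K=0,\qquad L=v(3z-4)/7,\qquad -1\le M\le0,
\]
where the last bounds come from \eqref{e:signs} and $v\,b\cdot\hy\le1$. Let
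\[
 Z=\max\{1,\,v^2(1+z)\}\in[1,5].
\]
Then
\begin{equation}\label{e:Z}
 w^2|\hy|^2\le Z,\qquad L\ge3Z/7-1 .
\end{equation}
The second inequality is clear when $Z=1$. Otherwise it reads $3vz(1-v)\ge3v^2+4v-7$, which holds because $v\le1$. We set
\[
 u=\frac{8-Z}7,\qquad a=1-u,\qquad \mu=\frac{20-3Z}{14},\qquad k(t)=t-\tfrac23t^2+\tfrac16t^3,
\]
and we choose
\begin{equation}\label{e:outchoice}
 U=(1-t)\big(1+(a-M)t\big),\qquad W=-t\omega,\qquad \omega=u-\mu k(t).
\end{equation}
The function $k$ increases from $0$ to $1/2$ on $[0,1]$. Hence $\omega\ge u-\mu/2=(12-Z)/28\ge1/4$.

\begin{lemma}\label{l:outside}
With the choices \eqref{e:outD} and \eqref{e:outchoice}, in $\{\rho>1\}$ we have $\dv X_0\le0$ and $|X_q-X_0|\le\sqrt2$ for all $q\in\cP$.
\end{lemma}

\begin{proof}
Here $\rho\,\partial_\rho=(1-t)\partial_t$, and $(4+(1-t)\partial_t)(tk)=2t$. Substituting in \eqref{e:div}, the terms with $M$ cancel and we find
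\[
 -\frac hA\dv X_0=t\,(L+6u-3-2\mu)=t\,(L+1-3Z/7).
\]
This is nonnegative by \eqref{e:Z}.

The $j$th component of $vD+\omega\hy$ is $\hy_j$ times a number in $[0,\omega]$, and the first component is $\omega$. This has two consequences. First, $\eta=b+Awt(vD+\omega\hy)$ satisfies $\eta_1=\|\eta\|$ and $\eta\cdot y\ge0$. By Lemma \ref{l:cube}(3) with $\gamma=0$, it is therefore enough to treat $q=e_1$. Second, $w^2|vD+\omega\hy|^2\le Z\omega^2$.

Write $U=U_0+|M|\,t(1-t)$, where $U_0=1-t(u+at)\in[0,1]$. Then $U^2+2tM\le U_0^2$. By \eqref{e:norm}, $|X_{e_1}-X_0|^2\le2-A^2t^2\Psi$, where
\[
 \Psi=2a+2\mu k/t-(u+at)^2-Z(u-\mu k)^2 .
\]
We have
\[
 k/t-(1-k)=\tfrac16t(1-t)(2-t)\ge0,\qquad 2k-t=\tfrac13t(1-t)(3-t)\ge0 .
\]
Consequently
\[
 \Psi\ge2a+2\mu(1-k)-(u+2ak)^2-Z(u-\mu k)^2 .
\]
The right side is concave in $k$, so we need only check $k=0$ and $k=1/2$. With $s=Z-2\in[-1,3]$, its values there are
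\[
 \frac{4-7s+9s^2-s^3}{49}\qquad\text{and}\qquad\frac{24-4s+18s^2-s^3}{784}.
\]
Both are positive, because $s^3\le3s^2$ and the quadratics $4-7s+6s^2$ and $24-4s+15s^2$ have negative discriminant.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t:main}
Let $h$ be the function of Theorem \ref{t:h}. Then the conical partition \eqref{e:cone} of $\R^7$ is minimizing for \eqref{e:area}, and it is not polyhedral.
\end{theorem}

\begin{proof}
We apply Lemma \ref{l:paired} to the fields $X_p$ of \eqref{e:Xp} and the field $X_0$ of \eqref{e:X0}. They are bounded. By Lemma \ref{l:cube}(1), Lemma \ref{l:formulas} and the formulas for $\dv X_0$ above, their divergences are bounded by a multiple of $1/|y|$, which is locally integrable.

Condition (1) follows from Lemma \ref{l:cube}(2), Theorem \ref{t:inside} and Lemma \ref{l:outside}.

For condition (2), recall that $\dv X_q\le0$ everywhere for $q\in\cP$. In $E_0$ we have $\dv X_0\ge0$ by Theorem \ref{t:inside}. In $E_p$ we have $\dv X_p=0$, and $\dv X_0\le0$ by Lemma \ref{l:outside}.

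For condition (3), the interface between $E_p$ and $E_q$ is empty when $q=-p$, and otherwise it lies in the hyperplane $\{(p-q)\cdot y=0\}$. There $X_p-X_q$ is continuous and equals $p-q=\sqrt2\,\nu_{pq}$. Almost every point of the interface between $E_p$ and $E_0$ has $y\in Q_p$. Near such a point $h$ is smooth and $X_0$ is continuous. By \eqref{e:match}, at that point
\[
 X_p-X_0=(-Ae_r,\,p+b)=\sqrt2\,\nu_{p0}.
\]
Thus the partition is minimizing.

Finally, the hypersurface $\{|x|=h(y)\}$ is invariant under rotations of $x$, and its normal has nonzero $x$-component $-Ae_r$. The normal therefore turns along each circle $\{|x|=h(y)\}\times\{y\}$, and no open piece of this hypersurface is flat.
\end{proof}

\begin{remark}
The fields in Sections \ref{s:inside} and \ref{s:outside} use only the properties listed in Theorem \ref{t:h}. Every function with those properties therefore gives a minimizing cone. We have not shown that $h$ is unique.
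\end{remark}

\end{document}
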